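\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}

\newcommand{\ric}{\textnormal{Ric}}
\newcommand{\tr}{\textnormal{tr}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\RCD}{\textnormal{RCD}}
\newcommand{\RK}{\mathcal{RK}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Smooth approximation and Hausdorff measures]{Smooth approximation and Hausdorff measures for RCD structures on singular K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

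\begin{abstract}
Let $\omega$ be a singular K\"ahler metric with Ricci curvature bounded below on a compact $n$-dimensional K\"ahler space $X$ with log terminal singularities. Its metric completion is known to be an RCD space homeomorphic to $X$. We prove that the homeomorphism is $(1+\epsilon)$-Lipschitz and an $\epsilon$-isometry for a suitable smooth K\"ahler form in the class of $\omega$. We also prove that every $k$-dimensional subvariety is $2k$-rectifiable for the RCD distance, with Hausdorff measure $\omega^k/k!$, and that the effective analytic cycles are exactly the integral cycles whose mass equals their degree. In particular, the singular set has finite $(2n-4)$-dimensional Minkowski content and its Hausdorff measure is an intersection number. No upper bound on the Ricci curvature is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Degenerate complex Monge-Amp\`ere equations produce K\"ahler metrics on the smooth part of a singular variety, and a basic problem is to understand the resulting distance along the singularities. For limits of polarized manifolds, the metric and algebraic structures were matched by Donaldson-Sun \cite{DS} and Liu-Sz\'ekelyhidi \cite{LS}. For metrics constructed directly on a singular variety, the link with RCD spaces was developed in \cite{Sz, GS, CCHSTT, FGS, GSS1}. These works determine the metric completion as a topological space. In this paper we determine its distance and its Hausdorff measures in terms of the complex structure.

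\begin{definition}
For $n\geq 2$, let $\RK(n)$ be the set of pairs $(X,\omega)$, where $X$ is a compact connected $n$-dimensional K\"ahler space with log terminal singularities and $\omega$ is a closed positive current in a K\"ahler class, such that
\begin{enumerate}
\item $\omega$ has bounded local potentials, and the density of $\omega^n$ with respect to a smooth adapted volume measure is in $L^p$ for some $p>1$,
\item $\omega$ is a smooth K\"ahler metric on the regular part $X^\circ$, and $\ric(\omega)\geq\lambda\omega$ there for some $\lambda\in\bR$.
\end{enumerate}
\end{definition}

This contains the class of the same name in \cite{FGS}. Indeed, the densities considered there are $e^{-f}$ with $f$ quasi-plurisubharmonic up to a bounded function, and they lie in $L^p$ by strong openness \cite{GZ}.

Fu-Guo-Song \cite[Theorems 1.1 and 1.2]{FGS} treated projective threefolds, as well as projective varieties with a special resolution. Guo-Song-Sturm \cite[Theorem 1.1 and Corollary 1.1]{GSS1} extended their conclusions to all of $\RK(n)$, and we take the following as known. The metric completion of $(X^\circ,\omega)$ is a non-collapsed RCD space homeomorphic to $X$. We write it as $(X,d,\mu)$, with $\mu=\omega^n/n!=\cH^{2n}$. Its metric singular set is $\cS=X\setminus X^\circ$.

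The same papers give two quantitative statements. First, $\omega\geq c\theta$ for a smooth K\"ahler form $\theta$ and some $c>0$ (see also \cite{CCHSTT}), so the identity map to $(X,\theta)$ is Lipschitz. Second, $\dim_{\cH}\cS\leq 2n-3$, and $\dim_{\cH}\cS\leq 2n-4$ if the Ricci curvature is also bounded above. Our first theorem gives the optimal form of both.

Throughout, Hausdorff measures $\cH^{m}$ and tubular neighborhoods $B_r(\cdot)$ refer to $d$, and $\nu(x)\in(0,1]$ is the volume density at $x$. The length distance of a smooth K\"ahler form $\theta$ on $X$ is denoted by $d_\theta$.

\begin{theorem}\label{main1}
Let $(X,\omega)\in\RK(n)$.
\begin{enumerate}
\item For every $\epsilon>0$ there is a smooth K\"ahler form $\theta\in[\omega]$ on $X$ such that
$$\theta\leq(1+\epsilon)\,\omega,\qquad d-\epsilon\leq d_\theta\leq(1+\epsilon)\,d .$$
\item The set $\cS$ is countably $(2n-4)$-rectifiable. If $S$ is the union of its irreducible components of dimension $n-2$, then
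$$\cH^{2n-4}(\cS)=\frac{[\omega]^{n-2}\cdot S}{(n-2)!},\qquad
\lim_{r\to0}\frac{\mu(B_r(\cS))}{r^4}=\frac{\pi^2}{2}\int_S\nu\,d\cH^{2n-4}.$$
\item The Laplacian of $\omega$ is essentially self-adjoint on $C_c^\infty(X^\circ)$.
\end{enumerate}
\end{theorem}

Since $\theta$ and $\omega$ have the same volume, the inequality $\theta\leq\omega$ would force $\omega=\theta$. So one cannot take $\epsilon=0$ in (1). The exponent in (2) is attained whenever $X$ is singular in codimension two. For a threefold, (2) says that the area of the singular set is the degree of its one-dimensional part.

Part (2) comes from a theorem about arbitrary subvarieties. Below, $\omega^k\wedge[V]$ is the Bedford-Taylor product.

\begin{theorem}\label{main2}
Let $(X,\omega)\in\RK(n)$ and let $V\subset X$ be a closed analytic subset of pure dimension $k$, with $1\leq k\leq n-1$.
\begin{enumerate}
\item $(V,d)$ is countably $2k$-rectifiable, and
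$$\cH^{2k}|_V=\frac{1}{k!}\,\omega^k\wedge[V].$$
This measure has the same null sets as Lebesgue measure on $V$.
\item At almost every $x\in V$, the current $\omega|_V$ has a positive definite density $\gamma_x$. In holomorphic coordinates $z$ on $V$,
$$d(x,y)=(1+o(1))\,|z(y)-z(x)|_{\gamma_x}\quad\text{as } y\to x \text{ in } V .$$
At almost every $x\in V$, every tangent cone of $X$ is a product $\bR^{2k}\times C$, in which $V$ converges to $\bR^{2k}\times\{o\}$.
\item As $r\to 0$,
$$\mu(B_r(V))=\frac{(\pi r^2)^{n-k}}{(n-k)!}\Big(\int_V\nu\,d\cH^{2k}+o(1)\Big).$$
\item If $V$ is connected, the length distance induced by $d$ on $V$ is finite, and the resulting metric space is homeomorphic to $V$.
\end{enumerate}
\end{theorem}

Thus the homeomorphism theorem is inherited by every subvariety. The two theorems together also give a metric characterization of subvarieties.

By an integral $2k$-cycle we mean a closed current $T$ on $X$ that is integer rectifiable in local embeddings. Its mass $\mathbf{M}(T)$ is the infimum of $\int_E m\,d\cH^{2k}$ over all representations of $T$ by an oriented rectifiable set $E$ with multiplicity $m\geq1$.

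\begin{theorem}\label{main3}
Let $(X,\omega)\in\RK(n)$ and $1\leq k\leq n-1$. Every integral $2k$-cycle $T$ satisfies
$$\mathbf{M}(T)\geq\frac{[\omega]^k\cdot T}{k!},$$
with equality if and only if $T$ is an effective analytic cycle. In particular, subvarieties minimize area in their homology classes, even when they lie inside $\cS$.
\end{theorem}

For smooth metrics this is Wirtinger's inequality combined with King's theorem \cite{Ki}.

Theorem \ref{main2} extends to currents that need not be smooth anywhere.

\begin{theorem}\label{main4}
Let $(X,\omega_j)\in\RK(n)$, with $X$, $[\omega_j]$ and $\lambda$ fixed. Suppose that the potentials of $\omega_j$ converge uniformly to those of a current $\omega$. Suppose also that the distances $d_j$ converge uniformly to a distance $d$ inducing the topology of $X$. Then Theorem \ref{main2} holds for $(X,\omega,d)$.
\end{theorem}

Such limits are how Guo-Song-Sturm construct the canonical distance of a current with quasi-plurisubharmonic Ricci potential; see \cite[Theorem 1.2]{GSS2} and \cite[Theorem 1.2]{GSS1}.

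The closest Riemannian result is due to Cheeger-Jiang-Naber \cite{CJN}, who proved rectifiability and Minkowski bounds for the singular strata of non-collapsed limits of smooth manifolds. We use neither their theory nor an approximation of $X$ by manifolds.

Our proofs start from peak functions, as in \cite{Ti, DS, LS}. The holomorphic maps that they provide are of the kind recently constructed on smooth manifolds, without any local potential, by Dai-Liu \cite{DL}. We need peak functions at \emph{every} almost conical scale, so we replace the holonomy argument of \cite{DS} by an estimate for $1$-forms. For Theorem \ref{main1}(1) we use Demailly's Bergman kernel regularization \cite{De}. We bound the Bergman metric sharply at almost conical scales, and then average over many scales. This works because the number of other scales is bounded, as in Cheeger-Naber \cite{CN}. Theorem \ref{main2}(2) is a metric differentiability statement in the sense of Kirchheim \cite{Kir}. The last step of (4) is a Morrey estimate of the type used by Y.~Li \cite{Li}.

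We prove the lower bound $\cH^{2k}(V\cap B(x,r))\geq cr^{2k}$ at every point of $V$, but we obtain a matching upper bound only at almost every point, with a constant depending on the point. We also make no claim about the curvature of the forms $\theta$ in Theorem \ref{main1}.

\section{Conical scales on singular K\"ahler spaces}

We rescale so that $\ric(\omega)\geq-\omega$. The Euclidean K\"ahler form is $\ddbar|z|^2/2$, and $\Delta=\tr_\omega\ddbar$ is half of the Riemannian Laplacian. We write $d^c=\sqrt{-1}(\dbar-\partial)$ and $d_x=d(x,\cdot)$. For a holomorphic function $F$ and a real function $u$,
\begin{gather*}
\Delta|F|^2=|\nabla F|^2,\qquad \ddbar|F|^2\leq|\nabla F|^2\omega,\\
\sqrt{-1}\,\partial u\wedge\dbar u\leq\tfrac12|\nabla u|^2\omega .
\end{gather*}

Fix $v>0$, $A>0$ and a dyadic number $r_1\leq1$ with the following two properties. First, $\mu(B(x,r))\geq vr^{2n}$ for all $x$ and all $r\leq r_1$. Second, every ball $B(x,2r_1)$ lies in a Stein open set $U$ on which $\omega=\ddbar\varphi$ with $|\varphi|\leq A$.

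We will use the Sobolev and Poincar\'e inequalities and the De Giorgi-Moser estimates on RCD spaces. We will also use the gradient estimate of \cite{Ji}: if $\Delta f=a$ is constant on $B(x,2r)$ and $r\leq1$, then
$$\sup_{B(x,r)}|\nabla f|\leq C\Big(r^{-1}\fint_{B(x,2r)}|f|+r|a|\Big).$$

The set $\cS$ has zero capacity \cite[Lemma 8.2]{GPSS}. Hence a bounded function that is smooth on $X^\circ$ and satisfies $\Delta f\geq-C$ there is a weak subsolution across $\cS$. In particular, holomorphic functions and potentials of $\omega$ are locally Lipschitz.

A continuous function that is plurisubharmonic on $X^\circ$ is plurisubharmonic on $X$. So an inequality on $X^\circ$ between closed $(1,1)$-forms with continuous potentials can be pulled back by any holomorphic map to $X$.

\begin{definition}
A scale $s\leq\delta r_1$ is $\delta$-conical at $x$ if $B(x,s/\delta)$ is $\delta s$-close, in the pointed Gromov-Hausdorff sense, to the ball of the same radius about the vertex of a metric cone.
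\end{definition}

Volume comparison and almost rigidity \cite{CC, CN, DG} give two facts. At a fixed point, all sufficiently small scales are $\delta$-conical. At every point,
\begin{equation}\label{count}
\text{at most } M(n,v,\delta) \text{ dyadic scales } s\leq r_1 \text{ are not $\delta$-conical.}
\end{equation}

A \emph{conical sequence} is a sequence of pointed spaces $(X_i,x_i)$ with the same $n$ and $v$, each rescaled by a $\delta_i$-conical scale at $x_i$, where $\delta_i\to0$. After passing to a subsequence, it converges to a non-collapsed $\RCD(0,2n)$ cone, and $x_i$ tends to a vertex $o$. We usually omit the index $i$.

By \cite{AH}, locally bounded solutions of $\Delta f=a$ subconverge along such a sequence, locally uniformly and strongly in $W^{1,2}_{loc}$. Conversely, every solution on the cone arises in this way. In particular, there are functions $b$, defined on balls whose radii tend to infinity, such that
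\begin{equation}\label{bdef}
\Delta b=n,\qquad b-d_x^2/2\to0\quad\text{locally uniformly.}
\end{equation}

\begin{lemma}\label{hess}
Let $b$ be any functions satisfying \eqref{bdef}, and put $H=|\nabla^2b-g|$ on $X^\circ$. On each ball $B$ of fixed radius about $x$,
\begin{gather*}
\sup_B\,(|\nabla b|^2-2b)\leq o(1),\qquad \int_BH^2=o(1),\\
\int H\zeta^2\leq o(1)\int(|\nabla\zeta|^2+\zeta^2)\quad\text{for all }\zeta\in W^{1,2}_0(B).
\end{gather*}
\end{lemma}

\begin{proof}
The function $P=|\nabla b|^2-2b$ is locally bounded, and it tends to zero in $L^1_{loc}$ by strong convergence. The Bochner formula gives
$$\Delta P=H^2+\ric(\nabla b,\nabla b)\geq H^2-o(1).$$
The first estimate follows from the mean value inequality. The second follows by testing against a cut-off function with bounded Laplacian \cite{MN}.

Since $|\nabla P|\leq2|\nabla b|H$, testing against $\zeta^2$ gives $\int H^2\zeta^2\leq C\int(|\nabla\zeta|^2+\zeta^2)$. For every $t>0$ we have $H\leq\min(H,t)+H^2/t$, and $\min(H,t)\to0$ in $L^n(B)$. The Sobolev inequality now gives the third estimate, on letting first $i\to\infty$ and then $t\to\infty$.
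\end{proof}

\section{$L^2$-estimates and peak functions}

For a locally Lipschitz real function $\psi$ near $x$, put
$$[\psi]_r=\inf_\vartheta\Big(\fint_{B(x,r)}|d^c\psi-d\vartheta|^2\Big)^{1/2},$$
where $\vartheta$ runs over the real functions in $W^{1,2}_{loc}(B(x,r))$. This measures how far $\psi$ is from the real part of a holomorphic function.

\begin{lemma}\label{gauge}
For every $R\geq10$ there is $\delta=\delta(n,v,R)>0$ with the following property. If $s$ is $\delta$-conical at $x$ and $\psi$ is a bounded function on $B(x,2Rs)$ with constant Laplacian, then
$$[\psi]_s\leq C_nR^ne^{-R/2}[\psi]_{Rs}+C_R\,s\Big(\fint_{B(x,Rs)}|\ddbar\psi|^2\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Rescale so that $s=1$, and take $b$ as in \eqref{bdef}. Let $\|\cdot\|$ be the $L^2$ norm on $B(x,R)$ with weight $e^{-b}$, and let $d^*_b$ be the corresponding adjoint of $d$. Let $\beta$ be a smooth $1$-form with compact support in $B(x,R)\cap X^\circ$. By the weighted Bochner formula and Lemma \ref{hess} with $\zeta=|\beta|$,
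\begin{equation}\label{witten}
\begin{aligned}
\|d\beta\|^2+\|d_b^*\beta\|^2&=\|\nabla\beta\|^2+\int(\ric+\nabla^2b)(\beta,\beta)e^{-b}\\
&\geq\tfrac9{16}\|\beta\|^2,
\end{aligned}
\end{equation}
provided $\delta$ is small.

Choose $\vartheta$ to minimize the norm of $h=d^c\psi-d\vartheta$. Then $d^*_bh=0$ and $dh=dd^c\psi$. We claim that \eqref{witten} holds for $\beta=\chi h$, where
$$\chi=\big(e^{-d_x/2}-e^{-(R-1)/2}\big)_+ .$$
Indeed, $d^c\psi$ is bounded and coclosed, so $\Delta\vartheta\in L^2_{loc}$. Multiply $\vartheta$ by a cut-off function with bounded Laplacian that equals $1$ near the support of $\chi$, and expand the product in eigenfunctions. The partial sums $\vartheta_l$ are Lipschitz, and smooth on $X^\circ$. The forms $\chi(d^c\psi-d\vartheta_l)$ converge to $\beta$ in the graph norm of $d+d_b^*$. They are bounded, so by zero capacity they are limits in this norm of smooth forms with compact support in $X^\circ$. This proves the claim.

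Now $|d\chi\wedge h|^2+\langle d\chi,h\rangle^2=|\nabla\chi|^2|h|^2$ and $|\nabla\chi|\leq\chi/2+e^{-R/2}$. Therefore
$$\tfrac34\|\chi h\|\leq\|dd^c\psi\|+\tfrac12\|\chi h\|+e^{-R/2}\|h\| .$$
On $B(x,1)$, the functions $\chi$ and $e^{-b}$ are bounded below by absolute constants. On $B(x,R)$ we have $e^{-b}\leq2$. The lemma follows from the minimality of $h$ and volume comparison.
\end{proof}

\begin{lemma}\label{gauge2}
There are $C=C(n,v)$ and $r_0=r_0(n,v,A,r_1)\in(0,r_1)$ with the following property. If $\varphi$ is a potential of $\omega$ on $B(x,r_1)$ with $|\varphi|\leq A$, then $[\varphi]_r\leq Cr$ for all $r\leq r_0$.
\end{lemma}

\begin{proof}
Fix a power $R$ of $2$ with $C_nR^{n+1}e^{-R/2}\leq1/2$. Put $t_j=R^{-j}r_1/4$ and $a_j=[\varphi]_{t_j}/t_j$. The gradient estimate bounds $a_0$ in terms of $n$, $A$ and $r_1$. We always have $a_{j+1}\leq Ca_j$. By Lemma \ref{gauge} and \eqref{count}, we have $a_{j+1}\leq a_j/2+C$ for all but $M(n,v)$ indices. Hence $a_j\leq C(2^{-j}a_0+1)$ with $C=C(n,v)$.
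\end{proof}

In the next proposition, $U\supset B(x,r_1)$ is a Stein open set on which $\omega$ has a potential $\varphi$ with $|\varphi|\leq A$. We also fix a $1$-Lipschitz holomorphic map $z:U\to\bC^N$ with $\ddbar|z|^2\leq\omega/4$. The choice $z=0$ is allowed.

\begin{proposition}\label{peak}
For every $\epsilon>0$ there is $\delta=\delta(n,v,\epsilon)>0$ with the following property. If $s\leq\delta r_0$ is $\delta$-conical at $x$, then there is a holomorphic function $f=f_{x,s}$ on $U$ such that
$$E=|f|e^{-\varphi/2s^2}-e^{-d_x^2/4s^2}$$
satisfies $|E(y)|\leq\epsilon$ whenever $B(y,s)\subset U$, and
\begin{equation}\label{moment}
\int_U\big(1+s^{-2}|z-z(x)|^2\big)E^2\,d\mu\leq\epsilon s^{2n}.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to argue along a conical sequence with $s/r_0\to0$. We rescale $\omega$, $\varphi$ and $z$ so that $s=1$, and we assume $z(x)=0$.

The function $\psi=\varphi-b$ is harmonic, and $\ddbar\psi\to0$ in $L^2_{loc}$ by Lemma \ref{hess}. Fix $\rho\geq1$. Lemma \ref{gauge2} gives $[\psi]_{3R\rho}\leq CR\rho$ for each fixed $R$ and all large $i$. Apply Lemma \ref{gauge} at the scale $3\rho$, and let first $i\to\infty$ and then $R\to\infty$. We obtain $[\psi]_{3\rho}\to0$.

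The function $\vartheta$ that realizes $[\psi]_{3\rho}$ is harmonic, because $d^c\psi$ is coclosed. So $G=\psi+\sqrt{-1}\vartheta$ is harmonic and $\dbar G\to0$ in $L^2(B(x,3\rho))$. The form $\dbar G$ is locally bounded and harmonic. By the Bochner formula and the mean value inequality, $\dbar G\to0$ uniformly on $B(x,2\rho)$.

Let $\chi$ be a Lipschitz cut-off function, equal to $1$ on $B(x,\rho)$ and supported in $B(x,2\rho)$. Put $f_0=\chi e^{G/2}$, so that $|f_0|^2e^{-\varphi}=\chi^2e^{-b}$. If we let $\rho\to\infty$ slowly enough along the sequence, then
$$\int(1+|z|^2)\,|\dbar f_0|^2e^{-\varphi}\to0 .$$

The weight $\phi=\varphi-\log(1+|z|^2)$ satisfies $\ric(\omega)+\ddbar\phi\geq\omega/2$. Removing from $U$ a principal divisor containing $\cS\cap U$ leaves a Stein manifold. There H\"ormander's theorem solves $\dbar w=\dbar f_0$ with $\int|w|^2e^{-\phi}\to0$. The function $f=f_0-w$ extends holomorphically over $U\cap X^\circ$ because it is locally square integrable, and then over $U$ by normality. It satisfies \eqref{moment}.

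It remains to bound $E$ pointwise. We have $\Delta(|f|^2e^{-\varphi})\geq-n|f|^2e^{-\varphi}$. By the mean value inequality, $|f|^2e^{-\varphi}$ is bounded at the points $y$ with $B(y,1)\subset U$, and it is small at those that are far from $x$.

On a ball of fixed radius about $x$, the function $q=fe^{-G/2}$ is bounded and tends to $1$ in $L^2$. Moreover, $\dbar q=-q\,\dbar G/2$ tends to zero uniformly. Thus $\Delta q$ is the divergence of a vector field that tends to zero uniformly. The De Giorgi-Moser estimate gives $q\to1$ locally uniformly. Since $|f|^2e^{-\varphi}=|q|^2e^{-b}$, this completes the proof.
\end{proof}

\begin{corollary}\label{charts}
There are $L=L(n,v)\geq2$ and $r_2=r_2(n,v,A,r_1)>0$ such that the following hold.
\begin{enumerate}
\item[(A)] For every $x$ and every $r\leq r_2$, there is a potential $u$ of $\omega$ on $B(x,r)$ with $|u|\leq Lr^2$. There is also a holomorphic $L/r$-Lipschitz map $\Phi:B(x,r)\to\bC^N$, with $N\leq L$, such that
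$$\Phi(x)=0,\qquad\ddbar|\Phi|^2\leq Lr^{-2}\omega,\qquad|\Phi|\geq2\ \text{ where } d_x>r/2 .$$
\item[(B)] For every $\epsilon>0$ there is $\delta=\delta(n,v,\epsilon)>0$ with the following property. If $s\leq\delta r_2$ is $\delta$-conical at $x$, then $\omega$ has a potential $u$ on $B(x,s/\epsilon)$ such that $|u-d_x^2/2|\leq\epsilon s^2$ and $\log(u+2\epsilon s^2)$ is plurisubharmonic.
\item[(C)] Every local holomorphic function $F$ is locally Lipschitz, and $\ddbar|F|^2\leq C_F\,\omega$ locally.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (C) follows from the gradient estimate. For (B), take
\begin{equation}\label{udef}
u=\varphi-s^2\log|f_{x,s}|^2 .
\end{equation}
Along a conical sequence, the rescaled functions $u$ satisfy \eqref{bdef}. By Lemma \ref{hess}, $|\nabla u|^2\leq2u+o(s^2)$. Hence $\sqrt{-1}\partial u\wedge\dbar u\leq(u+2\epsilon s^2)\omega$, which says that $\log(u+2\epsilon s^2)$ is plurisubharmonic.

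For (A), fix $\delta$ as in Proposition \ref{peak} with $\epsilon=1/100$. By \eqref{count}, there is a dyadic scale $s\in[r,Cr]$ that is $\delta$-conical at $x$. Then $f=f_{x,s}$ satisfies
\begin{equation}\label{nonvan}
1/4\leq|f|e^{-\varphi/2s^2}\leq2\quad\text{on }B(x,2s),
\end{equation}
and \eqref{udef} is the required potential.

Let $y$ satisfy $r/2\leq d(x,y)\leq r$. Choose a dyadic scale $t\in[cr,r/10]$ that is $\delta$-conical at both $x$ and $y$. Then $l=s^2/t^2$ is a bounded integer. The functions $F_1=f_{x,t}/f^l$ and $F_2=f_{y,t}/f^l$ are holomorphic and bounded by $C$ on $B(x,2r)$. The function
$$\Phi_y=F_1(x)F_2-F_2(x)F_1$$
vanishes at $x$. Proposition \ref{peak} and \eqref{nonvan} give $|\Phi_y(y)|\geq c$. By the gradient estimate, $|\Phi_y|\geq c/2$ on $B(y,c'r)$. A bounded number of these balls cover the annulus. We take the corresponding functions $\Phi_y$, multiplied by a constant, as the components of $\Phi$.
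\end{proof}

\section{Proof of Theorem \ref{main2}}

In this section we use only Corollary \ref{charts} and the fact that $(X,d,\mu)$ is a non-collapsed RCD space. Put $\sigma=\omega^k\wedge[V]/k!$. Let $\sigma_{ac}$ be its absolutely continuous part with respect to Lebesgue measure on the smooth part of $V$. Euclidean balls are denoted by $\bB$.

\subsection{Absolute continuity}

\begin{lemma}\label{ac}
There is $c=c(n,v)>0$ such that $\sigma(B(x,r))\geq cr^{2k}$ for all $x\in V$ and $r\leq r_2$. Moreover $\sigma=\sigma_{ac}$, and $\cH^{2k}$ vanishes on the Lebesgue null subsets of $V$.
\end{lemma}

\begin{proof}
Take $u$ and $\Phi$ from (A), and put $\Omega_t=\{|\Phi|<t\}$ and $\beta=\ddbar|\Phi|^2$. The map $\Phi:\Omega_2\to\bB(0,2)$ is proper. It is finite because $\Omega_2$ lies in a Stein set. Hence $\Phi(V\cap\Omega_2)$ is a $k$-dimensional analytic set through the origin.

The measure $\beta^k\wedge[V]$ is absolutely continuous, and it is bounded above by $Cr^{-2k}\sigma$. Lelong's inequality therefore gives
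\begin{equation}\label{lelong}
c\leq\int_{V\cap\Omega_2}\beta^k\leq Cr^{-2k}\sigma_{ac}(B(x,r)).
\end{equation}
This proves the lower bound.

Let $\chi\geq0$ be a smooth function of $|\Phi|^2$ with compact support in $\Omega_t$, where $t\leq2$. Then $-C\beta\leq\ddbar\chi\leq C\beta$. For $1\leq j\leq k$, integration by parts gives
\begin{align*}
\int_V\chi\,\omega^j\wedge\beta^{k-j}&=\int_Vu\,\ddbar\chi\wedge\omega^{j-1}\wedge\beta^{k-j}\\
&\leq Cr^2\int_{V\cap\Omega_t}\omega^{j-1}\wedge\beta^{k-j+1}.
\end{align*}
Apply this $k$ times, on nested sets between $\Omega_1$ and $\Omega_2$. Since $B(x,r/L)\subset\Omega_1$, we obtain from \eqref{lelong} the reverse inequality
\begin{equation}\label{reverse}
\sigma(B(x,r/L))\leq C\sigma_{ac}(B(x,r)).
\end{equation}

Every $x\in V$ admits arbitrarily small radii $r$ with
\begin{equation}\label{doubling}
\sigma(B(x,5r))\leq(5L)^{2k+1}\sigma(B(x,r/L)).
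\end{equation}
Otherwise $\sigma(B(x,r))=O(r^{2k+1})$ along a geometric sequence of radii, which contradicts the lower bound.

Let $N\subset V$ be Lebesgue null, and choose an open set $O\supset N$ with $\sigma_{ac}(O)<\epsilon$. The $5r$-covering lemma gives disjoint balls $B(x_j,r_j)\subset O$, centered on $N$ and satisfying \eqref{doubling}, such that the balls $B(x_j,5r_j)$ cover $N$. Their radii can be taken as small as we like. By \eqref{lelong}, \eqref{reverse} and \eqref{doubling},
$$\sum_jr_j^{2k}+\sum_j\sigma(B(x_j,5r_j))\leq C\sum_j\sigma_{ac}(B(x_j,r_j))\leq C\epsilon .$$
Hence $\cH^{2k}(N)=\sigma(N)=0$.
\end{proof}

\subsection{Differentiability of the distance}

The next lemma is a scale invariant form of the H\"older estimate for the distance; compare \cite[Theorem 1.2]{GSS1}.

\begin{lemma}\label{schwarz}
There is $\alpha=\alpha(n,v)>0$ with the following property. If $r\leq r_2$ and $\iota:\bB(0,\rho)\to B(x,r)$ is holomorphic with $\iota(0)=x$, then $d(x,\iota(z))\leq2r(|z|/\rho)^\alpha$.
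\end{lemma}

\begin{proof}
The Schwarz lemma gives $|\Phi\circ\iota(z)|\leq L|z|/\rho$. By (A), $\iota$ maps $\bB(0,\rho/L)$ into $B(x,2r/3)$. We conclude by iteration.
\end{proof}

Let $\iota:\bB(0,1)\to V$ parametrize an open piece of the smooth part of $V$. The coefficients of $\iota^*\omega$ are measures. So at almost every point, the rescalings of $\iota^*\omega$ converge weakly to a constant form $\gamma$. Coordinates on $V$ extend locally to $X$. Hence (C) gives $\gamma>0$ and, locally,
\begin{equation}\label{lower}
d(\iota(z),\iota(z'))\geq c|z-z'| .
\end{equation}
We define the norm $|z|_\gamma$ by $\gamma=\ddbar|z|_\gamma^2/2$.

\begin{lemma}\label{diff}
Suppose that the rescalings of $\iota^*\omega$ at $0$ converge weakly to a constant form $\gamma$, and put $x=\iota(0)$. Then
$$d(x,\iota(z))=|z|_\gamma+o(|z|).$$
As $s\to0$, the maps $z\mapsto\iota(sz)$ into $(X,d/s)$ are locally equicontinuous, and the rescalings of $\sigma$ converge weakly to $\gamma^k/k!$.
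\end{lemma}

\begin{proof}
Put $D(\rho)=\max_{|z|\leq\rho}d(x,\iota(z))$. Consider sequences $\rho_i,s_i\to0$ such that $\rho_i/s_i\to\kappa<\infty$, and such that $D(R\rho_i)\leq CRs_i$ for every fixed $R\geq1$ and all large $i$. By Lemma \ref{schwarz}, the maps $\iota(\rho_i\,\cdot)$ into $(X,d/s_i)$ are locally equicontinuous. After passing to a subsequence, the functions $d_x^2(\iota(\rho_i\,\cdot))/2s_i^2$ converge locally uniformly to a function $W\geq0$ on $\bC^k$. We have $W(0)=0$ and $W\leq C(1+|z|^2)$.

All small scales are almost conical at $x$. By (B), $W$ is therefore also the locally uniform limit of rescaled potentials of $\omega$. It follows that $\ddbar W=\kappa^2\gamma$, and that $\log W$ is plurisubharmonic or identically $-\infty$.

The function $W-\kappa^2|z|_\gamma^2/2$ is pluriharmonic with quadratic growth, and $W$ has a minimum at the origin. Hence
$$W=\kappa^2|z|^2_\gamma/2+\mathrm{Re}\,q(z)$$
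for a holomorphic quadratic form $q$. On a complex line through the origin, with coordinate $t$, we get $W=|t|^2(a+a'\cos(2\arg t+a''))$. Unless $W$ vanishes on this line, $\log(W/|t|^2)$ is subharmonic on $\bC^*$ and attains its maximum, so it is constant. In either case $a'=0$. Thus
\begin{equation}\label{Wlimit}
W=\kappa^2|z|_\gamma^2/2 .
\end{equation}

Suppose that $D(\rho)/\rho$ is unbounded as $\rho\to0$. Let $\rho_i$ maximize this quotient on $[1/i,1/2]$, and put $s_i=D(\rho_i)$. These sequences satisfy the conditions above with $\kappa=0$. But $\max_{|z|\leq1}W=1/2$, which contradicts \eqref{Wlimit}.

Therefore $D(\rho)\leq C\rho$, and we may take any sequence $\rho_i=s_i\to0$. Then \eqref{Wlimit} with $\kappa=1$ gives the expansion of $d$. The statement about $\sigma$ follows from the continuity of Bedford-Taylor products under uniform convergence of potentials.
\end{proof}

By Lemmas \ref{ac} and \ref{diff}, $\iota^*\sigma=\gamma^k/k!$, where $\gamma$ now denotes the density of $\iota^*\omega$. By the theorems of Lusin and Egorov, almost all of $\bB(0,1)$ is covered by countably many compact sets $K$ with two properties: $\gamma$ is continuous on $K$, and the expansion in Lemma \ref{diff} is uniform for base points in $K$.

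On a small enough piece of $K$, the map $\iota$ is $(1+\epsilon)$-bi-Lipschitz from a constant Hermitian metric close to $\gamma$. Hence $\iota(K)$ is rectifiable and $\cH^{2k}=\sigma$ on it. The rest of $V$ is null for both measures by Lemma \ref{ac}. This proves (1).

Let $x$ be the image of a density point of some $K$, and consider a tangent cone at $x$. The rescalings of $\iota$ subconverge locally uniformly to a map from $(\bC^k,\gamma)$ into this cone. Every point of $\bC^k$ is a limit of rescaled points of $K$, so the limit map is an isometric embedding. By \eqref{lower}, its image is the limit of $V$.

The image is a union of lines through the vertex. By the splitting theorem \cite{Gi}, it is a linear subspace of the Euclidean factor of the cone. So the cone is $\bR^{2k}\times C$, and $V$ converges to $\bR^{2k}\times\{o\}$. This proves (2).

\subsection{Volumes of tubes}

By Fubini's theorem,
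$$\mu(B_r(V))=\int_Vg_r\,d\sigma,\qquad g_r(x)=\int_{B(x,2r)\cap B_r(V)}\frac{d\mu(y)}{\sigma(B(y,2r))}.$$
Lemma \ref{ac} gives $\sigma(B(y,2r))\geq cr^{2k}$ for $y\in B_r(V)$. Hence $g_r\leq Cr^{2n-2k}$.

At a point $x$ as above, the rescalings of $V$, $\sigma$ and $\mu$ converge to the plane $\bR^{2k}\times\{o\}$, its Lebesgue measure, and the product measure on $\bR^{2k}\times C$. Thus $r^{2k-2n}g_r(x)$ converges to the same integral computed in the cone with $r=1$. Integrating first along $\bR^{2k}$, we see that this integral is the volume of the unit ball of $C$, which is $\nu(x)\pi^{n-k}/(n-k)!$. This value does not depend on the tangent cone. Dominated convergence proves (3).

\subsection{The length distance on $V$}

Now let $\iota:\bB(0,1)\to V$ be the composition of a coordinate chart on a resolution of $V$ with the projection to $V$. Let $e$ be the square root of the trace of the absolutely continuous part of $\iota^*\omega$. We work on a smaller ball.

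By Lemma \ref{schwarz} and (A), $\iota^*\omega$ has a potential of size $C\rho^{2\alpha}$ on every small ball of radius $2\rho$. Integration by parts gives
\begin{equation}\label{morrey}
\int_{\bB(p,\rho)}e^2\leq C\rho^{2k-2+2\alpha}.
\end{equation}

We claim that, for every $p$, almost every segment $I$ starting at $p$ satisfies
\begin{equation}\label{length}
\mathrm{length}_d(\iota(I))\leq C\int_Ie .
\end{equation}
For a small dyadic $r$, choose a maximal $r/L$-separated set $\{x_j\}\subset X$, and the maps $\Phi_j$ of (A) at scale $r$. Let $\chi_j$ be a smooth function of $|\Phi_j|^2$, equal to $1$ where $|\Phi_j|\leq1$ and to $0$ where $|\Phi_j|\geq3/2$. The supports of the $\chi_j$ have bounded overlap. The partition of unity $\eta_j=\chi_j/\sum_l\chi_l$ satisfies $\sum_j|\nabla(\eta_j\circ\iota)|\leq Ce/r$ almost everywhere, by (A).

The map $z\mapsto\sum_j\eta_j(\iota(z))\,d_{x_j}\in C^0(X)$ is smooth, and its derivative has norm at most $Ce$ almost everywhere. As $r\to0$, it converges uniformly to $z\mapsto d_{\iota(z)}$. Since $y\mapsto d_y$ is an isometric embedding, \eqref{length} follows from the lower semicontinuity of length.

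Let $\rho=|p-q|$ be small. Average \eqref{length} over the broken segments from $p$ to $q$ with corner in $\bB(\frac{p+q}2,\rho)$. By \eqref{morrey}, one of them has an image of length at most
$$C\sum_{w\in\{p,q\}}\int_{\bB(w,2\rho)}\frac{e(z)}{|z-w|^{2k-1}}\leq C\rho^\alpha .$$
So the projection from the resolution is continuous for the length distance on $V$. The resolution is compact and the length distance dominates $d$. Hence the length distance induces the topology of $V$, and it is finite if $V$ is connected. This proves (4).

\section{Proof of Theorem \ref{main1}}

Write $\omega=\theta_0+\ddbar\phi$ with $\theta_0$ a smooth K\"ahler form. By (C), $\theta_0\leq C\omega$.

\subsection{Local Bergman metrics}

Let $U$, $\varphi$ and $z$ be as in Proposition \ref{peak}, with $z$ an embedding. This can be arranged near any point by shrinking $U$ and $r_1$ and scaling $z$. Fix open sets $U'\Subset W\Subset U$. Constants in this section may depend on these choices.

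For $m=4^j$, let $K_m=\sum|f_l|^2$, where $\{f_l\}$ is an orthonormal basis of the holomorphic functions on $W$ for the norm $\|f\|^2=\int_W|f|^2e^{-m\varphi}d\mu$. Put
$$\varphi_m=m^{-1}\log(m^{-n}K_m).$$

By the open mapping theorem, these holomorphic functions extend, with bounded $L^2$ norm, to a small ambient ball about any given point. The minimal extension is linear. So wherever $K_m>0$, the function $\varphi_m$ is locally the restriction of a smooth plurisubharmonic function on the ambient space. For $x\in X^\circ$ and $\xi\in T^{1,0}_xX$, we have the extremal formulas
\begin{equation}\label{extremal}
K_m(x)=\sup_f\frac{|f(x)|^2}{\|f\|^2},\qquad
\partial\dbar\varphi_m(\xi,\overline\xi)=\sup_{f(x)=0}\frac{|df(\xi)|^2}{mK_m(x)\|f\|^2}.
\end{equation}

\begin{lemma}\label{rough}
For all large $m$, on $U'$ we have
$$|\varphi_m-\varphi|\leq C/m,\qquad|\nabla(\varphi_m-\varphi)|^2\leq C/m,\qquad0\leq\ddbar\varphi_m\leq C\omega .$$
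\end{lemma}

\begin{proof}
Let $x\in U'$. As in the proof of (A), choose a dyadic almost conical scale $s\in[m^{-1/2},Cm^{-1/2}]$. Then $l=ms^2$ is a bounded integer. The function $h=f_{x,s}^{\,l}$ satisfies $\|h\|^2\leq Cm^{-n}$, and $c\leq|h|^2e^{-m\varphi}\leq C$ on $B(x,2s)$.

For every holomorphic $f$ on $W$, the mean value inequality and the gradient estimate give
$$|f/h|^2+m^{-1}|\nabla(f/h)|^2\leq Cm^n\|f\|^2\quad\text{on }B(x,s).$$
With \eqref{extremal}, this gives $c\leq m^{-n}K_me^{-m\varphi}\leq C$ and $\ddbar\varphi_m\leq C\omega$. It also gives $|\nabla\log(K_m/|h|^2)|\leq C\sqrt m$. Finally, $m\varphi-\log|h|^2$ is bounded on $B(x,2s)$ and has Laplacian $mn$. Its gradient at $x$ is therefore at most $C\sqrt m$.
\end{proof}

\begin{lemma}\label{sharp}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Suppose $x\in U'\cap X^\circ$ and $s=m^{-1/2}$ is $\delta$-conical at $x$. Then, at $x$,
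$$\ddbar\varphi_m\leq(1+\epsilon)\omega,\qquad
\ddbar|\ell|^2\leq\Big(\sup_{B(x,\sqrt s)}|\nabla\ell|^2+\epsilon\Big)\ddbar\varphi_m$$
for every linear function $\ell$ of $z$ with coefficient vector of length at most $1$.
\end{lemma}

\begin{proof}
We argue along a conical sequence, rescaled so that $s=m=1$. Put $Z=\int e^{-d_x^2/2}d\mu$. Let $P$ be the probability measure on the limit cone that is proportional to $e^{-r^2/2}d\mu$, where $r=d_o$. It satisfies $\int r^2dP=2n$.

Let $F_i$ be locally bounded holomorphic functions on balls about $x_i$ whose radii tend to infinity, and let $F$ be their limit. Then $|F|^2$ is subharmonic, so its means over the spheres about $o$ are nondecreasing. Hence
\begin{equation}\label{cone1}
|F(o)|^2\leq\int|F|^2dP .
\end{equation}
We claim that if $F(o)=0$, then
\begin{equation}\label{cone2}
\limsup_i|\nabla F_i|^2(x_i)\leq\int|F|^2dP\leq\operatorname{ess\,sup}|\nabla F|^2 .
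\end{equation}

Let $\Lambda$ be the left side. By the Bochner formula, $\Delta|\nabla F_i|^2\geq-o(1)$ locally. These functions converge strongly in $L^1_{loc}$ to $e=|\nabla F|^2$, which is therefore subharmonic. Put $M(\rho)=\operatorname{ess\,sup}_{B(o,\rho)}e$. The mean value inequality, applied to $(|\nabla F_i|^2-M(\rho))_+$, gives $\Lambda\leq M(\rho)$ for every $\rho>0$.

By the weak Harnack inequality, the means of $e$ over $B(o,\rho)$ tend to $M(0+)$ as $\rho\to0$. By monotonicity, all spherical means of $e$ are then at least $\Lambda$. Now $\Delta|F|^2=e$ and $\Delta r^2=2n$. Integrating the resulting radial equation, we find that the spherical mean of $|F|^2$ at radius $r$ lies between $\Lambda r^2/2n$ and $(\operatorname{ess\,sup}e)\,r^2/2n$. This proves \eqref{cone2}.

Let $h$ be the peak function at $x$. If $f$ is holomorphic on $W$ and $\|f\|^2=Z$, then the limit $F$ of $f/h$ satisfies $\int|F|^2dP\leq1$. Also $\|h\|^2/Z\to1$ by \eqref{moment}. So \eqref{extremal} and \eqref{cone1} give
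$$Z\,K_m(x)e^{-\varphi(x)}\to1 .$$
The first inequality of the lemma now follows from \eqref{extremal} and the first inequality in \eqref{cone2}.

For the second, let $F$ be the limit of the rescaled functions $\ell-\ell(x)$, and use $f=h\cdot(\ell-\ell(x))$ in \eqref{extremal}. By \eqref{moment}, $\|f\|^2/Z\to\int|F|^2dP$. The ball $B(x,\sqrt s)$ has radius tending to infinity after rescaling, so the second inequality in \eqref{cone2} completes the proof.
\end{proof}

\subsection{Averaging and gluing}

Fix $\epsilon>0$, and let $\delta$ be given by Lemma \ref{sharp}. Choose $N\geq M(n,v,\delta)/\epsilon$ and put
$$\varphi'=\frac1N\sum_{j=J+1}^{J+N}\varphi_{4^j}.$$
At each point, all but $\epsilon N$ of the scales $2^{-j}$ are $\delta$-conical, by \eqref{count}. Given $\eta>0$, Lemmas \ref{rough} and \ref{sharp} show that, for large $J$,
\begin{equation}\label{avg}
|\varphi'-\varphi|\leq\eta^2,\quad|\nabla(\varphi'-\varphi)|\leq\eta,\quad0\leq\ddbar\varphi'\leq(1+C\epsilon)\omega
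\end{equation}
on $U'$. For $\ell$ as in Lemma \ref{sharp}, we also have at each $x\in U'\cap X^\circ$
\begin{equation}\label{avg2}
\ddbar|\ell|^2\leq\Big(\sup_{B(x,\eta)}|\nabla\ell|^2+C\epsilon\Big)\ddbar\varphi' .
\end{equation}

We glue these functions by Richberg's method. Cover $X$ by finitely many open sets $U_a''\Subset U_a'$, with each $U_a'$ as above. Choose the potentials $\varphi_a$ so that $\varphi_a-\phi$ is a smooth potential of $\theta_0$. Let $\tau_a:X\to[-1,0]$ be smooth, equal to $0$ on $U_a''$ and to $-1$ near $\partial U_a'$. The functions
$$\phi_a=\phi+\varphi_a'-\varphi_a+4\eta\tau_a$$
are smooth on $U_a'$. Let $\phi'$ be their regularized maximum of width $\eta$. By \eqref{avg}, $\phi_a$ does not contribute near $\partial U_a'$, so $\phi'$ is smooth on $X$.

We have
$$\theta':=\theta_0+\ddbar\phi'=\sum_a\lambda_a\big(\ddbar\varphi_a'+4\eta\ddbar\tau_a\big)+Q,$$
where $\lambda_a\geq0$, $\sum\lambda_a=1$, and $Q\geq0$ is the second order term. The regularized maximum commutes with the addition of constants, and its second derivatives are $O(1/\eta)$. Hence
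$$Q\leq C\eta^{-1}\max_{a,b}|\nabla(\phi_a-\phi_b)|^2\,\omega\leq C\eta\,\omega .$$

Choose $\eta$ much smaller than $\epsilon$, and put $\theta=(1-\epsilon)\theta'+\epsilon\theta_0$. The functions $\varphi'_a$ have smooth plurisubharmonic ambient extensions. So $\theta$ has smooth strictly plurisubharmonic ambient potentials, and it is a K\"ahler form in $[\omega]$. It satisfies
$$(1-\epsilon)\sum_a\lambda_a\ddbar\varphi_a'\leq\theta\leq(1+C\epsilon)\omega .$$

Letting $\epsilon\to0$, we obtain K\"ahler forms $\theta_j\in[\omega]$ with
\begin{equation}\label{upper}
\theta_j\leq(1+o(1))\omega,\qquad d_{\theta_j}\leq(1+o(1))d .
\end{equation}
They also have the following property. If $F$ is holomorphic on an open set and $|\nabla F|\leq1$ there, then on compact subsets
\begin{equation}\label{star}
\ddbar|F|^2\leq(1+o(1))\theta_j .
\end{equation}

To see this, extend $F$ locally to the ambient space and let $\ell$ be its differential at $x$. Since $z$ is Lipschitz, $|\nabla(F-\ell)|\leq C_F\eta$ on $B(x,\eta)$. Now apply \eqref{avg2} to a fixed multiple of $\ell$. Taking for $F$ small multiples of the coordinates $z$, we get in particular
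\begin{equation}\label{unif}
\theta_j\geq c\,\theta_0
\end{equation}
with $c>0$ independent of $j$.

\subsection{Convergence of the distances}

By \eqref{upper}, a subsequence of $d_{\theta_j}$ converges uniformly to a pseudo-distance $d'\leq d$. To prove Theorem \ref{main1}(1), it suffices to show that $d'=d$.

Inequality \eqref{star} holds on every smooth stratum of $X$, so it can be used along any Lipschitz path. Apply it to the components of the map $\Phi$ in (A). We find that, for fixed $x$ and $r\leq r_2$ and for large $j$, every path from $x$ that leaves $B(x,2r/3)$ has $\theta_j$-length at least $cr$. Hence $d'\geq c\min(d,r_2)$. So $d'$ is a geodesic distance that is bi-Lipschitz equivalent to $d$.

Let $\Gamma$ be a minimizing $d'$-geodesic, parametrized by $d$-arclength. For almost every $t$, its $d'$-speed exists at $t$, and
$$d(\Gamma(t+a),\Gamma(t+a'))=|a-a'|+o(|a|+|a'|);$$
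see \cite{Kir}. Fix such a $t$, put $x=\Gamma(t)$ and $y=\Gamma(t+s)$, and let $s\to0$. In each tangent cone at $x$, the curve converges to a line through the vertex. The cone splits along this line, and the limit of $y$ is also a vertex. Thus $s$ is almost conical at both $x$ and $y$.

Let $u_x$ and $u_y$ be the potentials \eqref{udef} at scale $s$. The function
$$h=(u_x-u_y)/s=s\log|f_{y,s}/f_{x,s}|^2$$
is locally the real part of a holomorphic function. After rescaling, it converges to a linear function of slope $1$ on the $\bR$-factor of the cone. By strong convergence, the Bochner formula and the mean value inequality, $|\nabla h|\leq1+o(1)$ on $B(x,Rs)$ for every fixed $R$. Also $h(y)-h(x)=s+o(s)$.

Fix $R$ so large that, for large $j$, almost minimizing $\theta_j$-paths from $x$ to $y$ stay in $B(x,Rs/2)$. Applying \eqref{star} along these paths and letting $j\to\infty$ gives $d'(x,y)\geq s-o(s)$. So the $d'$-speed of $\Gamma$ is at least $1$ almost everywhere. Hence $d'\geq d$, which proves (1).

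\subsection{The singular set}

Since $X$ is normal, the components of $\cS$ have dimension at most $n-2$. We apply Theorem \ref{main2} to the union of the components of each positive dimension. Its statements (1) and (3) are immediate for finite sets. The components of dimension less than $n-2$ have zero $\cH^{2n-4}$-measure, and their tubes have volume $O(r^6)$. This proves (2).

Using the cut-off functions of \cite{MN} on a cover of $\cS$ with bounded overlap, we obtain functions $\chi_r$ with values in $[0,1]$ that vanish near $\cS$, equal $1$ outside $B_r(\cS)$, and satisfy
$$r|\nabla\chi_r|+r^2|\Delta\chi_r|\leq C .$$
By (2), $\nabla\chi_r$ and $\Delta\chi_r$ are bounded in $L^2$.

Let $f$ be an eigenfunction of the self-adjoint Laplacian of $(X,d,\mu)$. It is Lipschitz, so $\chi_rf\to f$ in $L^2$ and $\Delta(\chi_rf)$ is bounded in $L^2$. The functions $\chi_rf$ lie in $W^{2,2}$ and have compact support in $X^\circ$. Therefore $(f,\Delta f)$ lies in the weak closure of the graph of $\Delta$ on $C_c^\infty(X^\circ)$, which equals its norm closure. The eigenfunctions span a core, and (3) follows.

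\section{Proof of Theorem \ref{main3}}

Represent $T$ by an oriented rectifiable set $E$ with multiplicity $m$. Stratify $X$ by complex manifolds. At almost every point of $E$, the tangent plane $\Pi$ lies in the tangent space of the stratum through that point.

Let $\theta_j$ be the forms of Section 5. Let $a_j$ be the $\theta_j$-area element of $\Pi$, and let $w_j$ be the restriction of $\theta_j^k/k!$ to $\Pi$. We regard both as densities with respect to the $\theta_0$-area. Wirtinger's inequality says that $w_j\leq a_j$. With \eqref{upper}, it gives
\begin{equation}\label{calib}
\frac{[\omega]^k\cdot T}{k!}=\int_Em\,w_j\leq\int_Em\,a_j\leq(1+o(1))\,\mathbf{M}(T).
\end{equation}
This proves the inequality. Effective analytic cycles give equality by Theorem \ref{main2}(1).

Conversely, suppose that equality holds. By \eqref{calib}, after passing to a subsequence, $a_j-w_j\to0$ almost everywhere. By Fatou's lemma, $\liminf a_j<\infty$ almost everywhere. Fix a point with both properties, and pass to a further subsequence along which $a_j$ is bounded there.

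By \eqref{unif}, the eigenvalues of the metric of $\theta_j$ on $\Pi$, relative to that of $\theta_0$, are bounded below. Their product is $a_j^2$, so they are also bounded above, and $w_j/a_j\to1$. Thus the K\"ahler angles of $\Pi$ with respect to $\theta_j$ tend to zero. Consequently, for each $\xi\in\Pi$, the $\theta_j$-distance from $J\xi$ to $\Pi$ tends to zero, where $J$ is the complex structure. By \eqref{unif} again, $J\xi\in\Pi$.

So $\Pi$ is a complex plane, and it has the complex orientation because $w_j>0$ for large $j$. By King's theorem \cite{Ki}, a closed integer rectifiable current whose tangent planes are almost everywhere complex and positively oriented is an effective analytic cycle. Applying this in local embeddings completes the proof.

\section{Non-smooth K\"ahler currents}

We prove Theorem \ref{main4}. The spaces $(X,d_j)$ have the same volume, a common Ricci lower bound and bounded diameter. Hence $(X,d,\cH^{2n})$ is a non-collapsed RCD space \cite{DG}, and $v$ can be chosen independently of $j$. The distances and the potentials converge uniformly, so the same is true of $r_1$ and $A$. Therefore Corollary \ref{charts} holds for $\omega_j$ with constants independent of $j$.

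The maps $\Phi$ in (A) are uniformly bounded, and they subconverge to a holomorphic map with the same properties for $(\omega,d)$. The potentials in (A) and (B) have the form \eqref{udef}, with the function $f$ bounded above and away from zero uniformly in $j$ at each fixed scale. So they subconverge locally uniformly to potentials of $\omega$.

A scale that is sufficiently conical for $d$ is $\delta$-conical for $d_j$ when $j$ is large, and plurisubharmonicity is preserved by uniform limits. Finally, the constants in (C) are uniform by the gradient estimate. Thus (A), (B) and (C) hold for $(X,\omega,d)$, and the proof in Section 4 applies without change.

\end{document}
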